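\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathcal{H}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The Griffiths singularity of random ferromagnets]{The exact rate of the Griffiths singularity for random Ising ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the law $\exp(-(A+o(1))/\theta)$, predicted by Bray and Huifang, for the proportion of Lee--Yang zeros within angle $\theta$ of the positive real axis, for the Ising model on $\Z^d$, $d\ge2$, with bounded iid ferromagnetic couplings. The law holds whenever the pressure is smooth in the field, which we show is equivalent to exponential decay of the averaged correlations. Otherwise the proportion is at least a power of $\theta$. We identify $A/\pi$ as the infimum of relative entropy per unit of spontaneous magnetization over stationary laws of the couplings. For couplings with two values, we describe the passage between the two regimes.
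\end{abstract}

\maketitle

\section{Introduction}

A basic problem about disordered systems is to measure the effect of rare regions. For Ising ferromagnets, the problem can be put in terms of the zeros of the partition function, which lie on the unit circle in the variable $z=e^{-2h}$, where $h$ is the field \cite{LY}. Griffiths \cite{Gri} discovered that in a diluted ferromagnet these zeros reach $z=1$ at temperatures where there is no spontaneous magnetization. Bray and Huifang \cite{BH} predicted the form of this singularity: the density of zeros at angle $\theta$ should behave like $\exp(-A/\theta)$, with a temperature-dependent constant $A$. We prove this prediction, in integrated form, and determine $A$.

Let $d\ge2$. The edges of $\Z^d$ carry iid couplings $J_e\ge0$, into which the inverse temperature is absorbed. Their common law $\rho$ has compact support, with maximum $b>0$, and their joint law is $\PP$. The empirical measure of the zeros in a large box converges almost surely to a deterministic probability measure $\nu$ on the circle. It has atoms in the diluted case, so we study the mass of the arc $I_\theta=\{e^{iu}:|u|\le\theta\}$ instead of a density.

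For a stationary law $Q$ of couplings in $[0,b]$, let $\Ent(Q)$ be its relative entropy per site with respect to $\PP$, and let $m(Q)=\E_Q\av{\sigma_0}^+$ be its spontaneous magnetization. With the convention $\inf\emptyset=\infty$, set
\begin{equation}\label{eq:A}
A=\pi\,\inf\left\{\frac{\Ent(Q)}{m(Q)}:\ Q\text{ stationary},\ m(Q)>0\right\}.
\end{equation}
We write $\av{\cdot}^0$ for the free infinite-volume state and $\beta_c$ for the critical coupling of the homogeneous model.

\begin{theorem}\label{main}
For every $d\ge2$ and every $\rho$ as above, precisely one of two alternatives occurs.
\begin{enumerate}
\item $\E\av{\sigma_0\sigma_x}^0$ decays exponentially in $|x|$. Then $A>0$ and
\[
\lim_{\theta\downarrow0}\theta\log\nu(I_\theta)=-A.
\]
The constant $A$ is finite if and only if $b>\beta_c$.
\item $\nu(I_\theta)\ge\theta^{13d}$ for all sufficiently small $\theta>0$.
\end{enumerate}
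\end{theorem}

The first alternative occurs exactly when the pressure $f(h)$ is $C^\infty$ (Corollary \ref{smooth}). Thus every smooth Griffiths singularity in this class of models has the predicted form, and tails such as $\exp(-\theta^{-1/2})$ never occur. The same corollary gives the growth of the Taylor coefficients,
\[
|f^{(2k)}(0)|=\big((2k)!\big)^2\,\big(2/A+o(1)\big)^{2k}.
\]
We apply the theorem to couplings with one subcritical and one supercritical value (Theorem \ref{example}). There is a critical concentration of strong bonds below which the first alternative holds, and at and above which the second holds. We do not treat subexponential prefactors, nor the separate question of whether the boundary between the alternatives is the onset of spontaneous magnetization.

The form of the singularity has a long history in physics. Harris \cite{Har} and Bray and Moore \cite{BM} argue for an essential singularity in dilute magnets. Bray and Huifang \cite{BH} derive their law in a soluble infinite-range model and extend it heuristically to short-range models. Ruiz-Lorenzo \cite{RL} studies the zeros numerically in two dimensions, and Laumann, Scardicchio and Sondhi \cite{Lau} compute their density on the Bethe lattice at infinite coupling. Chan, Goldenfeld and Salamon \cite{CGS} take the law as the basis of a scaling theory.

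The rigorous results known to us concern the existence and the smoothness of the singularity. Griffiths \cite{Gri} and S\"ut\H{o} \cite{Sut} prove non-analyticity for diluted models, and Barata and Marchetti \cite{BaM} treat diluted Cayley trees. Von Dreifus, Klein and Perez \cite{DKP} prove infinite differentiability under a percolation condition. Camia, Jiang and Newman \cite{CJN} show that Ursell functions and the first zero are monotone in the couplings, and Jiang and Newman \cite{JN} identify the limit of the first zero in the homogeneous model. At infinite coupling, the rate reduces to that of the cluster size distribution in percolation, studied by Kunz and Souillard \cite{KS}. At positive temperature, we know of no earlier proof that the limit in Theorem \ref{main}(1) exists for any law with $b>\beta_c$, diluted or not.

Our setting is linked to an example of Gonz\'alez-Tokman and Oldfield \cite{GTO}. They describe random compositions of Blaschke products on the circle through a random limit of orbits in the disc. The Poisson kernel of this limit gives the invariant measure, and sufficiently fast convergence of interior orbits carries over to the circle. The maps $((w+a)/(1+aw))^2$ in their example form the zero-field Ising recursion on the binary tree, whose connection with Lee--Yang zeros is developed by Chio, He, Ji and Roeder \cite{CHJR}. On $\Z^d$ there is no recursion, so the theorems of \cite{GTO} do not apply, but there is a resemblance. The odds of a single spin form a random Blaschke product in $z$, which converges in the disc as the volume grows, and $\nu$ is read off from the Poisson kernel of the limit. The convergence is fast enough to reduce the tail of $\nu$ to the law of the first zero on a torus of side about $\theta^{-4}$.

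We then show that a zero at angle $\theta$ costs as much as an ordered region of total magnetization $\pi/\theta$. For the lower bound we build such a region from a near-minimizer of \eqref{eq:A}. For the upper bound we prove a zero-free criterion in terms of cluster sizes, and a quenched large deviation estimate for clusters of arbitrary shape. The reduction to tori parallels Klopp's periodic approximation for Lifshitz tails \cite{Klo}, and \eqref{eq:A} is in the spirit of Donsker and Varadhan \cite{DV}.

Section \ref{sec:main} contains the proof of Theorem \ref{main} and its consequences for the pressure. Section \ref{sec:example} treats two-valued couplings. Two technical steps of the lower bound are deferred to the appendices.

\section{Asymptotic behavior of the zeros for random ferromagnets}\label{sec:main}

\subsection{Notation and preliminaries}

Let $|x|$ be the sup norm, $\Lambda_r(x)=\{y:|y-x|\le r\}$, $\partial\Lambda_r(x)=\{y:|y-x|=r\}$ and $\Lambda_r=\Lambda_r(0)$. The torus $T_\ell=(\Z/\ell\Z)^d$ always has $\ell$ a power of two and iid couplings of law $\rho$. In a graph of degree at most $2d$, a vertex lies in at most $e^{c_0k}$ connected sets of at most $k$ vertices, where $c_0=\log(4de)$.

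For an edge $e=xy$ and a set of sites $S$, put $\sigma_e=\sigma_x\sigma_y$ and $M_S=\sum_{x\in S}\sigma_x$. On a finite graph $G$, the state $\av{\cdot}_G$ has weights $\exp(\sum_eJ_e\sigma_e)$. On a box, $\av{\cdot}^+_\Lambda$ is this state conditioned on $\sigma=1$ on $\partial\Lambda$. By the Griffiths (GKS) inequalities, spin correlations increase with the couplings and with nonnegative fields. Hence $\av{\cdot}_\Lambda$ and $\av{\cdot}_\Lambda^+$ converge to states $\av{\cdot}^0$ and $\av{\cdot}^+$.

Let $\phi_G$ be the free random-cluster measure with cluster weight $2$ and $p_e=1-e^{-2J_e}$, let $\phi^1_\Lambda$ be the wired one, and let $C_x$ be the vertex set of the cluster of $x$. We use the FKG inequality, the domain Markov property, and monotonicity in the couplings and boundary conditions \cite{Grim}. The Edwards--Sokal coupling gives $\av{\sigma_x\sigma_y}_G=\phi_G(x\lr y)$ and
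\begin{equation}\label{eq:ES}
\phi_G(\text{all }e\in F\text{ open})=\Big\langle\prod_{e\in F}p_e\mathbf 1_{\{\sigma_e=1\}}\Big\rangle_G,
\end{equation}
together with their plus and wired versions. It also gives
\begin{equation}\label{eq:cos}
\av{e^{itM_G}}_G=\phi_G\Big(\prod_{\text{clusters }C}\cos(t|C|)\Big).
\end{equation}

Let $O_r(x)=\{x\lr\partial\Lambda_r(x)\}$ and
\[
m_r(x)=\av{\sigma_x}^+_{\Lambda_r(x)}=\phi^1_{\Lambda_r(x)}(O_r(x)).
\]
This is a continuous increasing function of the couplings in $\Lambda_r(x)$, and it decreases to $\av{\sigma_x}^+$ as $r\to\infty$. If the boxes $\Lambda_r(x_i)\subset T_\ell$ are disjoint, comparison with wired boundary conditions gives
\begin{equation}\label{eq:product}
\phi_{T_\ell}\Big(\bigcap_iO_r(x_i)\Big)\le\prod_im_r(x_i).
\end{equation}
A plus boundary acts as a field on the adjacent sites, and by the GHS inequality the magnetization is concave along rays of nonnegative fields. Therefore
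\begin{equation}\label{eq:GHS}
m_r(x)\le2db\sum_{|y-x|=r-1}\av{\sigma_x\sigma_y}_{\Lambda_{r-1}(x)}.
\end{equation}

Attach to each site the $d$ edges leaving it in the positive directions. Then $\Ent(Q)$ is the limit of $|\Lambda_L|^{-1}$ times the relative entropy of $Q$ with respect to $\PP$ on the edges attached to $\Lambda_L$. We use three facts from \cite[Chapter 15]{Geo}. The functional $\Ent$ is weakly lower semicontinuous. It equals its average over the ergodic decomposition. Finally, for a continuous local function $F$ with translates $F_x$,
\begin{equation}\label{eq:VP}
\lim_{L\to\infty}\frac1{|\Lambda_L|}\log\E\exp\sum_{x\in\Lambda_L}F_x=\max_{Q\text{ stationary}}\big(\E_QF-\Ent(Q)\big).
\end{equation}

Call a box $\Lambda_k(x)$ \emph{good} if the configuration restricted to it has a cluster which touches all its faces and contains every open path in the box of diameter at least $k$. We need the following results on the homogeneous model.

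\begin{theorem}\label{pure}
Let $J\equiv\beta$, and let $m^*(\beta)=\av{\sigma_0}^+$.
\begin{enumerate}
\item If $\beta<\beta_c$, then $\av{\sigma_0\sigma_x}^0$ decays exponentially \cite{ABF}.
\item $m^*(\beta)>0$ if and only if $\beta>\beta_c$ (\cite{ADS} and references there).
\item $\av{\cdot}^0$ and $\av{\cdot}^+$ agree on even local functions \cite{Bod06,Rao}.
\item If $\beta>\beta_c$, the probability that $\Lambda_k$ is good under the random-cluster measure on $\Lambda_{2k}$ tends to $1$ as $k\to\infty$, uniformly in the boundary condition.
\end{enumerate}
\end{theorem}

For $d\ge3$, item (4) is due to Pisztora \cite{Pis} and Bodineau \cite{Bod05}; see \cite{DGR} for this formulation. For $d=2$, item (1) and \eqref{eq:GHS}, applied to the dual model, show that with high probability no dual path of diameter $k/10$ meets $\Lambda_k$. This implies (4).

\subsection{Limits in the disc}

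Give each site of a finite graph $G$ a complex field $h_x$, and put $z_x=e^{-2h_x}$. Up to a nonvanishing factor, the partition function is
\[
\Xi_G=\sum_{S\subset G}\ \prod_{x\in S}z_x\prod_{xy:\,x\in S,\,y\notin S}e^{-2J_{xy}}.
\]
The Lee--Yang theorem \cite{LY} states that $\Xi_G\ne0$ when all $|z_x|<1$. On the diagonal $z_x=z$, spin-flip symmetry then places all $|G|$ zeros on the circle. Let $\nu_G$ be their empirical measure, and let $\theta_G>0$ be the smallest angle of a zero.

Write $\Xi_G=\Xi^++z_x\Xi^-$, with $\Xi^\pm$ independent of $z_x$, and set $B_x=z_x\Xi^-/\Xi^+$. By the Lee--Yang theorem, $|B_x|\le|z_x|$ on the polydisc. The magnetization at $x$ is
\[
g_x=1-2z_x\frac{\partial\log\Xi_G}{\partial z_x}=\frac{1-B_x}{1+B_x},
\]
so $\re g_x>0$ there. On the diagonal, $B_x$ is a real rational function with $B_x(1/z)=1/B_x(z)$, and hence a finite Blaschke product. Let $P_z(\zeta)=(1-|z|^2)/|\zeta-z|^2$ be the Poisson kernel. By Herglotz's theorem there are probability measures $\nu_x$ on the circle with
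\begin{equation}\label{eq:Poisson}
\re g_x(z)=P_{B_x(z)}(-1)=\int P_z\,d\nu_x .
\end{equation}
Since $\sum_xg_x(z)=|G|\int\frac{\zeta+z}{\zeta-z}\,d\nu_G(\zeta)$, we have $\sum_x\nu_x=|G|\nu_G$.

The next lemma rests on the classical locality of the Mayer expansion; compare \cite{PR}.

\begin{lemma}\label{limit}
As $L\to\infty$, the Blaschke products $B_0$ of the boxes $\Lambda_L$ converge in the disc to a function $B_J$. Almost surely, $\nu_{\Lambda_L}$ converges weakly to the measure $\nu$ determined by
\[
\int P_z\,d\nu=\E\,P_{B_J(z)}(-1).
\]
The Fourier coefficients of $\nu$ and $\E\nu_{T_\ell}$ agree up to order $\ell/4$.
\end{lemma}

\begin{proof}
Consider a monomial in the Taylor series of $\log\Xi_G$, and let $S$ be the set of sites whose variables occur in it. Its coefficient is unchanged if we put $z_y=0$ for $y\notin S$. The resulting polynomial involves only edges meeting $S$, and it factors over the components of $S$. So the coefficient depends only on those edges, and it vanishes unless $S$ is connected.

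Consequently the Taylor coefficients of $g_x(z)$ and $B_x(z)$ up to order $k$, and the Fourier coefficients of $\nu_x$ up to order $k$, depend only on the couplings in $\Lambda_k(x)$. By the Schwarz lemma, the products $B_0$ of two boxes containing $\Lambda_k$ differ by at most $2|z|^{k+1}$, so they converge. Up to boundary terms, each Fourier coefficient of $\nu_{\Lambda_L}$ is a spatial average of a bounded local function, and it converges by the ergodic theorem. If $k\le\ell/4$, this local function has the same law on $T_\ell$ as on $\Z^d$.
\end{proof}

We now transfer this information to the circle. Let $\ell(\theta)$ be the power of two in $[\theta^{-4},2\theta^{-4})$.

\begin{proposition}\label{transfer}
Fix $\varepsilon\in(0,1)$. For all small $\theta$, with $\ell=\ell(\theta)$,
\begin{align*}
\nu(I_\theta)&\ge\ell^{-d}\,\PP\big(\theta_{T_\ell}\le(1-\varepsilon)\theta\big)-e^{-\theta^{-3/2}},\\
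\nu(I_\theta)&\le\PP\big(\theta_{T_\ell}\le(1+\varepsilon)\theta\big)+e^{-\theta^{-3/2}}.
\end{align*}
\end{proposition}

\begin{proof}
Let $k=\ell/4$. The probability density on $[-\pi,\pi]$ proportional to $\cos^{2k}(u/2)$ is a trigonometric polynomial of degree $k$. Its mass on $|u|>\varepsilon\theta/2$ is at most $\eta=(2k+1)e^{-k\varepsilon^2\theta^2/16}$. Convolving it with the indicator of $I_{\alpha+\varepsilon\theta/2}$ gives a trigonometric polynomial of degree at most $k$, lying between $\mathbf 1_{I_\alpha}-\eta$ and $\mathbf 1_{I_{\alpha+\varepsilon\theta}}+\eta$. By Lemma \ref{limit}, it has the same integral against $\nu$ and $\E\nu_{T_\ell}$. Take $\alpha=(1-\varepsilon)\theta$ and $\alpha=\theta$, and use
\[
\ell^{-d}\,\PP(\theta_{T_\ell}\le u)\le\E\nu_{T_\ell}(I_u)\le\PP(\theta_{T_\ell}\le u).
\]
For small $\theta$ we have $2\eta\le e^{-\theta^{-3/2}}$.
\end{proof}

Positivity of the Poisson kernel lets us detect a zero from a part of the graph.

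\begin{lemma}\label{detect}
If $\av{\cos(tM_S)}_G<0$ for some $S\subset G$ and $t>0$, then $\theta_G\le2t$.
\end{lemma}

\begin{proof}
On $\{\re h_x>0\text{ for all }x\}$, let $\Phi$ be the branch of $\log\av{\exp\sum_xh_x\sigma_x}_G$ that is real for real fields. The derivative of $\im\Phi$ with respect to $\im h_x$ is $\re g_x>0$. So for $\eta>0$,
\[
0\le\im\Phi(\eta+it\mathbf 1_S)\le\im\Phi(\eta+it\mathbf 1_G).
\]
If $\theta_G>2t$, then $\av{e^{iuM_G}}_G>0$ for $u\in[0,t]$, and the right side tends to $0$ with $\eta$. It follows that $\av{e^{itM_S}}_G\ge0$.
\end{proof}

Conversely, a zero-free arc forces decay of correlations. This principle goes back to Penrose and Lebowitz \cite{PL}. We need a form with explicit dependence on the arc.

\begin{lemma}\label{gap}
There is an absolute constant $C$ such that, if $0<\theta\le\min(\theta_G,1)$ and $x,y$ are at graph distance $k\ge1$, then $\av{\sigma_x\sigma_y}_G\le C\theta^{-2}e^{-k\theta/12}$.
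\end{lemma}

\begin{proof}
Let $u(h)$ be $\partial g_x/\partial h_y$ evaluated at the uniform field $h$. It is even, it is holomorphic for $|h|<\theta/2$, and $u(0)=\av{\sigma_x\sigma_y}_G$. Let $\re h>0$ and $z=e^{-2h}$. The Schwarz--Pick lemma in the variable $h_y$ and \eqref{eq:Poisson} give
\[
|u(h)|\le\frac{\re g_x}{\re h}\le\frac{4}{\operatorname{dist}(z,\operatorname{supp}\nu_G)^2}.
\]
Thus $|u|\le C\theta^{-2}$ both for $|h|\le\theta/4$ and for $|z|\le e^{-\theta/8}$. By the proof of Lemma \ref{limit}, $u$ vanishes to order at least $k$ at $z=0$. The Schwarz lemma and evenness give $|u|\le C\theta^{-2}e^{-k\theta/8}$ for $|\re h|\ge\theta/8$. This covers two thirds of the circle $|h|=\theta/4$, and subharmonicity of $\log|u|$ finishes the proof.
\end{proof}

\subsection{Characterization of exponential decay}

Let $R\ge2$ be a power of two and let $\ell\ge8R$. Partition $T_\ell$ into cubes of $R^d$ sites, called \emph{blocks}. Two blocks are adjacent if an edge joins them. Given the couplings, take $q$ independent samples of $\phi_{T_\ell}$. Call a block \emph{active} if $O_R(y)$ occurs for one of its sites $y$ in one of the samples. Put
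\[
\gamma(R,q)=e^{c_0}\big(qR^d\,\E m_R(0)\big)^{4^{-d}}.
\]

\begin{lemma}\label{blocks}
If $\gamma(R,q)\le1$, the averaged probability that a given block lies in a connected set of $k$ active blocks is at most $\gamma(R,q)^k$.
\end{lemma}

\begin{proof}
Among $k$ blocks, there are $k'\ge4^{-d}k$ whose indices are congruent modulo $4$. Boxes of radius $R$ centered in different ones are disjoint. Choose a site and a sample for each of these blocks. By \eqref{eq:product} and independence of the couplings, they are all active with averaged probability at most $(qR^d\,\E m_R(0))^{k'}$. Now sum over the connected sets.
\end{proof}

\begin{proposition}\label{criterion}
The following are equivalent.
\begin{enumerate}
\item $\E\av{\sigma_0\sigma_x}^0$ decays exponentially.
\item $\gamma(R,1)<1$ for some $R$.
\item There is $\lambda_0>0$ with $\E\phi_{T_\ell}(|C_0|\ge s)\le e^{-2\lambda_0s}$ for all large $\ell$ and $s$.
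\end{enumerate}
They hold if $\nu(I_\theta)<\theta^{13d}$ along some sequence $\theta\downarrow0$.
\end{proposition}

\begin{proof}
Statement (1) implies (2) by \eqref{eq:GHS}. A cluster with at least $s>(2R+1)^d$ sites meets a connected set of at least $s/R^d$ blocks, all of them active. So (2) implies (3). Every box embeds in large tori, so (3) implies (1) by GKS.

For $\theta$ in the given sequence, take $\ell=\ell(\theta)$ and $R=\ell/8$. Proposition \ref{transfer} gives $\PP(\theta_{T_\ell}\le\theta/2)\le2\ell^d\theta^{13d}$. By \eqref{eq:GHS}, GKS and Lemma \ref{gap},
\[
R^d\,\E m_R(0)\le C'\ell^{2d}\big(\ell^d\theta^{13d}+\theta^{-2}e^{-(R-1)\theta/24}\big)\longrightarrow0 .
\]
Hence (2) holds.
\end{proof}

\subsection{Zeros created by rare regions}

Here we prove the lower bound, which needs no decay assumption. Suppose $A<\infty$. Then $m^*(b)\ge m(Q)>0$ for some $Q$, so $b>\beta_c$. Fix $b'\in(\beta_c,b)$.

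The quantity $m(Q)$ refers to plus boundary conditions, while a rare region has to order by itself. The next two lemmas, proved in Appendices \ref{app:network} and \ref{app:free}, allow us to arrange this at a small cost in entropy.

\begin{lemma}\label{network}
There are periodic edge sets $W$ of arbitrarily small density with the following property. Uniformly over all couplings with $J\ge b'$ on some translate of $W$,
\[
\lim_{K\to\infty}\liminf_{L\to\infty}\frac1{|\Lambda_L|^2}\sum_{x,y\in\Lambda_L}\phi_{\Lambda_L}\big(\Lambda_K(x)\lr\Lambda_K(y)\big)=1 .
\]
\end{lemma}

\begin{lemma}\label{free}
Let $J$ have a stationary law, let $J'$ have law $\PP$, and let $U_e$ be iid uniform on $[0,1]$, the three families being independent. Put $J^s_e=\max(J_e,J'_e)$ if $U_e\le s$, and $J_e^s=J_e$ otherwise. For almost every $s\in(0,1)$, the free and plus states of $J^s$ almost surely agree on even local functions.
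\end{lemma}

\begin{lemma}\label{choice}
For every $\lambda>A/\pi$ there is an ergodic $Q$ with $\Ent(Q)<\lambda m(Q)$ such that, $Q$-almost surely, the free and plus states agree on even local functions, and $J\ge b'$ on a translate of a set $W$ from Lemma \ref{network}.
\end{lemma}

\begin{proof}
Start with a stationary law satisfying $\Ent<\lambda m$. Suppose we apply independent Markov kernels to the edges, the kernel at $e$ sending $\rho$ to a measure bounded by $c_e\rho$. By the data processing inequality, the relative entropy on a finite edge set grows by at most $\sum_e\log c_e$.

First replace $J_e$, on a uniformly random translate of $W$, by its maximum with an independent sample of $\rho(\,\cdot\,|[b',b])$. For a fixed translate we can take $c_e=1+1/\rho([b',b])$ on these edges and $c_e=1$ elsewhere. The resulting bound passes to the mixture by convexity. Next apply Lemma \ref{free}, for which $c_e=1+s$. Neither step decreases $m$. So if $s$ and the density of $W$ are small, we obtain a stationary law with $\Ent<\lambda m$ and both almost sure properties. Some ergodic component of it inherits all three.
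\end{proof}

\begin{lemma}\label{ordered}
Let $Q$ be as in Lemma \ref{choice}, $m=m(Q)$ and $X=M_{\Lambda_L}/|\Lambda_L|$. Set
\[
Y_L=\av{X^4}^+_{\Lambda_L}-2m^2\av{X^2}_{\Lambda_L}+m^4 .
\]
Then $\E_QY_L\to0$. Moreover, $\av{(X^2-m^2)^2}_{T_\ell}\le Y_L$ for $\ell>2L+1$, whatever the couplings outside $\Lambda_L$.
\end{lemma}

\begin{proof}
The last inequality follows from GKS, and it shows that $Y_L\ge0$. If four boxes $\Lambda_r(x_i)\subset\Lambda_L$ are disjoint, then $\av{\prod_i\sigma_{x_i}}^+_{\Lambda_L}\le\prod_im_r(x_i)$ by GKS. The ergodic theorem gives $\limsup_L\E_Q\av{X^4}^+_{\Lambda_L}\le(\E_Qm_r(0))^4$, which tends to $m^4$ as $r\to\infty$. It remains to prove that $\liminf_L\E_Q\av{X^2}_{\Lambda_L}\ge m^2$.

Fix $K<K'<K''$ and write $\phi=\phi_{\Lambda_L}$. Let $x,y\in\Lambda_{L-K''}$ with $|x-y|>2K'$. Let $N_x$ be the event that two sites of $\Lambda_K(x)$ are joined to $\partial\Lambda_{K'}(x)$, but are not joined to each other inside $\Lambda_{K'}(x)$. Comparison of boundary conditions gives
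\[
\phi(N_x)\le n_x:=\sum_{u,v\in\Lambda_K(x)}\Big(\av{\sigma_u\sigma_v}^+_{\Lambda_{K'}(x)}-\av{\sigma_u\sigma_v}_{\Lambda_{K'}(x)}\Big),
\]
and $\E_Qn_0\to0$ as $K'\to\infty$. Also $\phi(O_{K'}(x))\ge o_x:=\phi_{\Lambda_{K''}(x)}(O_{K'}(x))$. By \eqref{eq:ES}, the free and wired random-cluster measures have the same infinite-volume limit. Hence $\lim_{K''\to\infty}o_x\ge\av{\sigma_x}^+$.

If $O_{K'}(x)$, $O_{K'}(y)$ and $\Lambda_K(x)\lr\Lambda_K(y)$ occur, and $N_x$ and $N_y$ do not, then $x\lr y$. By FKG,
\[
\av{\sigma_x\sigma_y}_{\Lambda_L}\ge o_xo_y-n_x-n_y-\phi\big(\Lambda_K(x)\not\lr\Lambda_K(y)\big).
\]
Average over $x$, $y$ and the couplings. Let $L$, $K''$, $K'$ and $K$ tend to infinity in this order. The ergodic theorem and Lemma \ref{network} give the claim.
\end{proof}

\begin{proposition}\label{lower}
For every $\rho$, $\liminf_{\theta\downarrow0}\theta\log\nu(I_\theta)\ge-A$.
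\end{proposition}

\begin{proof}
We may assume $A<\infty$. Take $\lambda>A/\pi$, $\varepsilon\in(0,1)$, and $Q$, $m$ as above. Put $t=(1-\varepsilon)\theta/2$, and let $L$ be minimal with $tm|\Lambda_L|\ge(1+\varepsilon)\pi/2$. Then $tm|\Lambda_L|\to(1+\varepsilon)\pi/2$ as $\theta\downarrow0$, and $2L+1<\ell=\ell(\theta)$. Since $\big||X|-m\big|\le|X^2-m^2|/m$, on the event $\{Y_L\le\eta\}$ we have
\[
\av{\cos(tM_{\Lambda_L})}_{T_\ell}\le\cos(tm|\Lambda_L|)+t|\Lambda_L|\sqrt\eta/m .
\]
Fix $\eta>0$ so that this is negative for all small $\theta$. By Lemma \ref{detect}, $\theta_{T_\ell}\le(1-\varepsilon)\theta$ on this event.

The event depends only on the couplings in $\Lambda_L$, and its $Q$-probability tends to $1$. The entropy inequality gives
\[
Q(Y_L\le\eta)\log\frac1{\PP(Y_L\le\eta)}\le(\Ent(Q)+o(1))|\Lambda_L|+\log2 .
\]
So $\PP(Y_L\le\eta)\ge e^{-\lambda m|\Lambda_L|}$ for large $L$. By Proposition \ref{transfer}, the lower limit is at least $-\pi\lambda(1+\varepsilon)/(1-\varepsilon)$. Let $\varepsilon\downarrow0$ and $\lambda\downarrow A/\pi$.
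\end{proof}

\subsection{Zero-free arcs}

The product in \eqref{eq:cos} is positive unless some cluster has at least $\pi/(2t)$ sites. Its expectation can, however, be far smaller than the probability of such a cluster. The next lemma compares the two contributions by deleting large clusters one at a time.

\begin{lemma}\label{zerofree}
Let $\varepsilon\in(0,1)$ and $\delta>0$. The following holds for all $n\ge n_0(\varepsilon,\delta,d)$. Suppose that $G$ has degree at most $2d$, that $|G|\le e^{\sqrt n}$, and that
\begin{equation}\label{eq:tail}
\phi_G(|C_x|\ge s)\le e^{-\delta s}\qquad\text{for all $x$ and all integers }s\ge n .
\end{equation}
Then $\theta_G>(1-\varepsilon)\pi/n$.
\end{lemma}

\begin{proof}
Fix $0\le t\le(1-\varepsilon)\pi/(2n)$. We show that \eqref{eq:cos} is positive. Let $\psi(k)=\cos(tk)$ for $k<n$, and $\psi(k)=0$ for $k\ge n$. Then $0\le\psi\le1$ and $\psi(j+k)\le\psi(j)\psi(k)$. Also $\psi(k)\ge e^{-\kappa tk}$ for $k<n$, where $\kappa=\tan((1-\varepsilon)\pi/2)$.

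For an induced subgraph $H$ of $G$, put $w(H)=\phi_H(\prod_C\psi(|C|))>0$. The product is a decreasing function of the configuration, and its factors are at most $1$. Hence $w(H')\ge w(H)$ when $H'\subset H$. By monotonicity, \eqref{eq:tail} holds for $H$ as well.

Let $D\subset H$ have at least $n$ sites, let $\varpi(D)=\phi_H(D\text{ is a cluster})$, and suppose $\varpi(D)>0$. Let $C_D$ be the union of the clusters meeting $D$. Put $s=\delta^{-1}\log(4/\varpi(D))$, so that $s\ge n$ by \eqref{eq:tail}. The event that $D$ lies in a single cluster is increasing, and has probability at least $\varpi(D)$. So for $x\in D$, FKG gives
\[
\varpi(D)\,\phi_H(|C_D|\ge s)\le\phi_H(|C_x|\ge s)\le\varpi(D)/4 .
\]
For large $n$ we also have $|G|e^{-\delta n}\le1/4$. Thus with probability at least $1/2$, $|C_D|<s$ and all clusters have fewer than $n$ sites. Given $C_D$ and the edges meeting it, the rest of the configuration has law $\phi_{H\setminus C_D}$, and $w(H\setminus C_D)\ge w(H\setminus D)$. With $u=\kappa t/\delta$, we obtain
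\[
w(H)\ge\tfrac12e^{-\kappa ts}\,w(H\setminus D)=\tfrac12\big(\varpi(D)/4\big)^{u}\,w(H\setminus D).
\]
For large $n$, $u\le\min(1/2,\delta/(4c_0))$. H\"older's inequality then gives, for $k\ge n$,
\[
\sum_{D\ni x,\,|D|=k}\varpi(D)^{1-u}\le e^{c_0uk}e^{-\delta(1-u)k}\le e^{-\delta k/4}.
\]
Therefore, for large $n$,
\begin{equation}\label{eq:third}
\sum_{|D|\ge n}\varpi(D)\,w(H\setminus D)\le4|G|\sum_{k\ge n}e^{-\delta k/4}\,w(H)\le\tfrac13w(H).
\end{equation}

Now let $v(H)=\phi_H(\prod_{|C|<n}\cos(t|C|))$. Singling out one large cluster, when there is one, gives
\[
v(H)\le w(H)+\sum_{|D|\ge n}\varpi(D)\,v(H\setminus D).
\]
By \eqref{eq:third} and induction on $|H|$, we have $v(H)\le\frac32w(H)$. Finally, \eqref{eq:cos} differs from $w(G)$ by at most $v(G)-w(G)\le w(G)/2$, so it is positive.
\end{proof}

\begin{definition}
A number $\lambda>0$ is a \emph{cluster rate} if there is $\delta>0$ such that, for all large $\ell$ and $s$,
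\[
\PP\big(\phi_{T_\ell}(|C_0|\ge s)>e^{-\delta s}\big)\le e^{-\lambda s}.
\]
\end{definition}

\begin{corollary}\label{upper}
If $\lambda$ is a cluster rate, then $\limsup_{\theta\downarrow0}\theta\log\nu(I_\theta)\le-\pi\lambda$.
\end{corollary}

\begin{proof}
Let $\ell=\ell(\theta)$ and $n=\lfloor(1-\varepsilon)\pi/((1+\varepsilon)\theta)\rfloor$. Condition \eqref{eq:tail} fails on $T_\ell$ with probability at most $\ell^d\sum_{s\ge n}e^{-\lambda s}$. When it holds, $\theta_{T_\ell}>(1+\varepsilon)\theta$ by Lemma \ref{zerofree}. Apply Proposition \ref{transfer} and let $\varepsilon\downarrow0$.
\end{proof}

\subsection{The cost of a large cluster}

We now show that every $\lambda<A/\pi$ is a cluster rate. Formula \eqref{eq:A} concerns structures of positive density, whereas a cluster may be thin. The following lemma deals with this by packing translates.

\begin{lemma}\label{packing}
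Let $0<\lambda<A/\pi$ and $\eta>0$. There is $r$ such that, for all large $\ell$ and all $\Gamma\subset T_\ell$,
\[
F(\Gamma):=\log\E\exp\Big(\lambda\sum_{y\in\Gamma}m_r(y)\Big)\le\eta|\Gamma| .
\]
\end{lemma}

\begin{proof}
Replacing the torus by a box changes $O(r\ell^{d-1})$ terms of the sum. So by \eqref{eq:VP}, $\ell^{-d}F(T_\ell)$ tends to
\[
F_r=\max_Q\big(\lambda\E_Qm_r(0)-\Ent(Q)\big),
\]
which decreases in $r$. Let $Q$ be a weak limit point of maximizers as $r\to\infty$. Since $m_r\le m_k$ for $r\ge k$ and $\Ent$ is lower semicontinuous, $\lim_rF_r\le\lambda\E_Qm_k(0)-\Ent(Q)$ for every $k$. Thus $\lim_rF_r\le\lambda m(Q)-\Ent(Q)\le0$. With $\kappa=\eta/(1+\lambda)$, we can therefore fix $r$ such that $F(T_\ell)\le\kappa^2\ell^d$ for all large $\ell$.

Let $\Gamma\ne\emptyset$ and $j=\lceil\kappa\ell^d/|\Gamma|\rceil$. By averaging over independent uniform translations, we find translates $\Gamma_1,\dots,\Gamma_j$ of $\Gamma$ with
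\[
\sum_{i<i'}|\Gamma_i\cap\Gamma_{i'}|\le\binom j2\frac{|\Gamma|^2}{\ell^d}\le j\kappa|\Gamma| .
\]
Since $k\le1+\binom k2$ for all $k\ge0$ and $0\le m_r\le1$, it follows that
\[
\sum_i\sum_{y\in\Gamma_i}m_r(y)\le\sum_{y\in T_\ell}m_r(y)+j\kappa|\Gamma| .
\]
Each $m_r(y)$ is an increasing function of independent variables. Harris's inequality gives
\[
jF(\Gamma)\le F(T_\ell)+\lambda j\kappa|\Gamma|\le(1+\lambda)j\kappa|\Gamma| .\qedhere
\]
\end{proof}

We cannot afford a union bound over the shapes of the cluster under $\phi$, because the available thermal estimate is weaker than their entropy. We use independent replicas to predict the shape instead.

\begin{proposition}\label{rate}
If $\E\av{\sigma_0\sigma_x}^0$ decays exponentially, then every $\lambda\in(0,A/\pi)$ is a cluster rate.
\end{proposition}

\begin{proof}
Choose $\lambda'\in(\lambda,A/\pi)$ and $\varepsilon\in(0,1/2)$ such that
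\[
\lambda'':=(1-2\varepsilon)\lambda'-(c_0+1)\varepsilon>\lambda .
\]
By \eqref{eq:GHS}, $\E m_R(0)$ decays exponentially. So we can fix $R$ such that, with $q=R^d$, we have $\gamma(R,q)\le e^{-(\lambda'+1)/\varepsilon}$. Let $r$ be given by Lemma \ref{packing} for $\lambda'$ and $\eta=R^{-d}$. Take $\ell$ and $s$ large, with $s>(2\max(r,R)+1)^d$, and write $\phi=\phi_{T_\ell}$.

\emph{Step 1: two conditions on the couplings.} Let $\mathcal B$ be the event, for $q$ samples, that the block of $0$ lies in a connected set of more than $\varepsilon s$ active blocks. By Lemma \ref{blocks} and Markov's inequality,
\begin{equation}\label{eq:c1}
\phi^{\otimes q}(\mathcal B)\le e^{-s}
\end{equation}
except with probability $e^{-\lambda's}$. Let $\mathcal A$ be the family of connected unions of at most $\varepsilon s$ blocks that contain $0$. It has at most $e^{c_0\varepsilon s}$ members, each with at most $\varepsilon sR^d$ sites. By Lemma \ref{packing} and a union bound,
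\begin{equation}\label{eq:c2}
\sum_{y\in\Gamma}m_r(y)\le(1-2\varepsilon)s\qquad\text{for all }\Gamma\in\mathcal A
\end{equation}
except with probability $e^{-\lambda''s}$. For large $s$, the two exceptional probabilities add up to at most $e^{-\lambda s}$. Fix couplings satisfying \eqref{eq:c1} and \eqref{eq:c2}.

\emph{Step 2: a fixed shape.} For $\Gamma\in\mathcal A$, let $N_\Gamma=\sum_{y\in\Gamma}\mathbf 1_{O_r(y)}$. Split the sites into residue classes modulo a fixed power of two larger than $2r$, and let $k$ be the number of classes. Apply H\"older's inequality over the classes. Within each class, expand $\prod_y(1+(e^{uk}-1)\mathbf 1_{O_r(y)})$ and use \eqref{eq:product}. For $u>0$ this gives
\[
\phi(e^{uN_\Gamma})\le\exp\Big(\frac{e^{uk}-1}{k}\sum_{y\in\Gamma}m_r(y)\Big).
\]
Take $u$ small and use \eqref{eq:c2}. We obtain $\delta_1=\delta_1(\varepsilon,k)>0$ such that
\begin{equation}\label{eq:shape}
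\phi\big(N_\Gamma\ge(1-\varepsilon)s\big)\le e^{-\delta_1s}\qquad\text{for all }\Gamma\in\mathcal A .
\end{equation}

\emph{Step 3: replicas.} Let $\delta=\min(\delta_1/2,1/(2q))$, and suppose that $\phi(|C_0|\ge s)>e^{-\delta s}$. Draw $q$ independent samples from $\phi$ conditioned on $|C_0|\ge s$. In sample $i$, choose by a fixed rule a connected set $S_i\subset C_0$ of $s$ sites containing $0$. The blocks met by the sets $S_i$ are active and form a connected set. By \eqref{eq:c1}, with probability at least $1-e^{-s/2}$ there are at most $\varepsilon s$ of them.

In that case, for some $i$, at most $\varepsilon s/q$ blocks are met by $S_i$ and by no other $S_j$. These blocks contain at most $\varepsilon s$ sites. Let $\Gamma^{(i)}$ be the union of the blocks met by the $S_j$ with $j\ne i$. Then $\Gamma^{(i)}\in\mathcal A$. Since $O_r(y)$ occurs in sample $i$ for every $y\in S_i$, that sample has $N_{\Gamma^{(i)}}\ge(1-\varepsilon)s$.

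But $\Gamma^{(i)}$ is independent of sample $i$. By \eqref{eq:shape}, the probability that this happens for some $i$ is at most $qe^{(\delta-\delta_1)s}$. So $1-e^{-s/2}\le qe^{-\delta_1s/2}$, which is false for large $s$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Suppose that $\E\av{\sigma_0\sigma_x}^0$ decays exponentially. By Proposition \ref{criterion}(3) and Markov's inequality, $\lambda_0$ is a cluster rate. Proposition \ref{lower} and Corollary \ref{upper} then give $A\ge\pi\lambda_0>0$. Together with Proposition \ref{rate}, they show that $\theta\log\nu(I_\theta)\to-A$. In particular, the second alternative fails.

We have seen that $A<\infty$ implies $b>\beta_c$. Conversely, let $\beta_c<b'<b$, and let $Q$ be iid with marginal $\rho(\,\cdot\,|[b',b])$. Then $\Ent(Q)=-d\log\rho([b',b])<\infty$ and $m(Q)\ge m^*(b')>0$, so $A<\infty$.

If the decay is not exponential, the second alternative holds by the last assertion of Proposition \ref{criterion}.
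\end{proof}

\subsection{Consequences for the pressure}

Let $f(h)$ be the almost sure limit of $|\Lambda_L|^{-1}\log\av{e^{hM_{\Lambda_L}}}_{\Lambda_L}$, for real $h$. It is even and continuous.

\begin{corollary}\label{smooth}
The pressure $f$ is $C^\infty$ if and only if the first alternative of Theorem \ref{main} holds. In that case,
\[
\lim_{k\to\infty}\left(\frac{|f^{(2k)}(0)|}{((2k)!)^2}\right)^{1/(2k)}=\frac2A .
\]
In particular, $f$ is never analytic at $0$ when $b>\beta_c$.
\end{corollary}

\begin{proof}
Regard $\nu$ as a measure on angles $\theta\in(-\pi,\pi]$, and let $\mu$ be the sum of its images under the maps $\theta\mapsto\theta/2+\pi j$, $j\in\Z$. For $h>0$, Lemma \ref{limit} and the partial fraction expansion of $\coth$ give
\[
f'(h)=\int P_{e^{-2h}}\,d\nu=\int\frac{h}{h^2+t^2}\,d\mu(t).
\]
Put $\mu_k=\int t^{-2k}d\mu=\int(2/\theta)^{2k}d\nu+O(1)$, for $k\ge1$.

In the first alternative, all $\mu_k$ are finite. Differentiation under the integral shows that $f$ is smooth, with $f^{(2k)}(0)=(-1)^{k-1}(2k-1)!\,\mu_k$. Under $\nu$, the variable $1/|\theta|$ has tail $e^{-(A+o(1))x}$. Comparison with exponential variables gives $(\mu_k/(2k)!)^{1/(2k)}\to2/A$, also when $A=\infty$.

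Conversely, suppose $f$ is smooth. Then $G_0(s)=\int(s+t^2)^{-1}d\mu=f'(\sqrt s)/\sqrt s$ has an asymptotic power series as $s\downarrow0$. Let $G_k(s)=\int t^{-2k}(s+t^2)^{-1}d\mu$. If $G_k$ has such a series, then $\mu_{k+1}=G_k(0+)<\infty$ by monotone convergence, and $G_{k+1}(s)=(\mu_{k+1}-G_k(s))/s$ has one too. So all $\mu_k$ are finite. Hence $\nu(I_\theta)=O(\theta^{k})$ for every $k$, which excludes the second alternative.
\end{proof}

\section{A transition between essential and power-law singularities}\label{sec:example}

Fix $0\le a<\beta_c<b$, and let $\rho=p\delta_b+(1-p)\delta_a$. The choice $a=0$ is the bond-diluted ferromagnet. For $a>0$ the lattice stays connected, so there are no isolated finite pieces to produce zeros. Write $A(p)$ for the constant \eqref{eq:A}.

\begin{theorem}\label{example}
There is $p_*\in(0,1)$ with the following properties.
\begin{enumerate}
\item If $0<p<p_*$, then $\nu(I_\theta)=\exp(-(A(p)+o(1))/\theta)$, and
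\[
0<A(p)\le\frac{\pi d\log(1/p)}{m^*(b)} .
\]
\item If $p\ge p_*$, then $\nu(I_\theta)\ge\theta^{13d}$ for all small $\theta$.
\item There is $c>0$ such that $A(p)\ge c\log(1/p)$ for all small $p$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{example}(1) and (2)}

\begin{proof}
Each $\gamma(R,1)$ is continuous and nondecreasing in $p$. By Proposition \ref{criterion} and Theorem \ref{pure}(1) and (2), the set of $p$ with exponential decay is an interval $[0,p_*)$ with $0<p_*\le1$. Both statements follow from Theorem \ref{main}. The bound on $A(p)$ comes from the law concentrated on $J\equiv b$.

It remains to see that $p_*<1$. For $v\in\Z^d$, call $\Lambda_k(kv)$ \emph{perfect} if $J\equiv b$ on $\Lambda_{2k}(kv)$. Fix a small $\eta>0$. By Theorem \ref{pure}(4) and the domination theorem of \cite{LSS}, recalled in Appendix \ref{app:network}, we can choose $k$ so that, for any couplings, the boxes that are good or imperfect dominate site percolation of density $1-\eta$. For $p$ near $1$, so do the perfect boxes under $\PP$. The good boxes then dominate site percolation of density $(1-\eta)^2$ under the averaged measure, in every volume. The large clusters of neighboring good boxes meet. So $\E m_r(0)$ does not tend to $0$, and exponential decay fails by \eqref{eq:GHS}.
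\end{proof}

\subsection{Proof of Theorem \ref{example}(3)}

\begin{proof}
Put $\tau=4^{-d}/2$, and let $\alpha$ be the value of $R^dm_R(0)$ for $J\equiv a$. By Theorem \ref{pure}(1) and \eqref{eq:GHS}, we can fix $R$ with $e^{c_0}\alpha^{\tau}\le e^{-1}$. Call a block \emph{clean} if $J\equiv a$ on $\Lambda_R(y)$ for all its sites $y$. A block fails to be clean with probability at most $d(3R)^dp$.

Let $s>(2R+1)^d$ and $k=\lceil s/R^d\rceil$. In each connected set of $k$ blocks containing the block of $0$, mark at least $4^{-d}k$ blocks with indices congruent modulo $4$. In every such set at least half of the marked blocks are clean, except with probability
\[
e^{c_0k}2^k\big(d(3R)^dp\big)^{\tau k}\le p^{c_1s},
\]
where $c_1=\tau/(2R^d)$ and $p$ is small. Outside this exceptional event, \eqref{eq:product} gives $\phi_{T_\ell}(|C_0|\ge s)\le e^{c_0k}\alpha^{\tau k}\le e^{-s/R^d}$. Thus $c_1\log(1/p)$ is a cluster rate. Corollary \ref{upper} and Proposition \ref{lower} give the claim.
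\end{proof}

\appendix

\section{A sparse network of strong bonds}\label{app:network}

We use two facts about percolation. First, suppose that each variable of a $\{0,1\}$-valued field on a graph of bounded degree equals $1$ with conditional probability at least $1-\eta$, given the variables beyond a fixed distance. Then the field dominates an iid field whose density tends to $1$ as $\eta\to0$ \cite{LSS}. Second, in Bernoulli percolation of density close to $1$, the largest cluster in $\Lambda_n$ differs from the part of the infinite cluster in $\Lambda_n$ by $o(n^d)$ sites, in probability \cite{DP,Pis}.

\begin{proof}[Proof of Lemma \ref{network}]
Let $N\ge10$. Let $W$ consist of the edges of the boxes $\Lambda_{2k}(kv)$, where $v\in\Z^d$ has at least $d-1$ coordinates divisible by $N$. Its density is $O(1/N)$, uniformly in $k$. It has finitely many translates, and the events in the lemma are increasing. So it suffices to treat $J=b'\mathbf 1_W$, the argument being the same for each translate.

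Call a bond of the lattice $Nk\Z^d$ \emph{open} if all $N+1$ boxes $\Lambda_k(kv)$ centered on it are good. We consider only bonds whose boxes $\Lambda_{2k}(kv)$ lie in $\Lambda_L$. Condition on the states of all bonds sharing no endpoint with a given one. By Theorem \ref{pure}(4), the given bond is open with conditional probability tending to $1$ as $k\to\infty$, for fixed $N$. Fix $k$ so that the open bonds dominate Bernoulli percolation of density close to $1$.

The large cluster of a good box crosses its overlap with a neighboring box, and so meets the large cluster of that box if it is good too. Hence boxes centered at two vertices of the same Bernoulli cluster are joined by an open path. By the second fact above, the expected proportion of $x\in\Lambda_L$ that are farther than $K-k$ from the largest Bernoulli cluster has an upper limit, as $L\to\infty$, which tends to $0$ as $K\to\infty$. This proves the lemma.
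\end{proof}

\section{Agreement of the free and plus states}\label{app:free}

The first step below adapts the thermodynamic argument of Lebowitz \cite{Leb}. The second is a local modification of coupled dynamics, in the manner of Bezuidenhout, Grimmett and Kesten \cite{BGK}.

\begin{proof}[Proof of Lemma \ref{free}]
\emph{Step 1: edges that can be raised.} Let $Z^0_\Lambda$ and $Z^+_\Lambda$ be the free and plus partition functions of $J^s$ on a box $\Lambda$. Their logarithms differ by $O(|\partial\Lambda|)$. With $w_e=\max(J'_e-J_e,0)$, Russo's formula gives
\[
\frac{d}{ds}\E\log Z^0_\Lambda=\sum_{e\subset\Lambda}\E\Big[\log\big(\cosh w_e+\av{\sigma_e}_\Lambda\sinh w_e\big)\ \Big|\ U_e>s\Big],
\]
and likewise for the plus state. By GKS, $\av{\sigma_e}_\Lambda\le\av{\sigma_e}^0\le\av{\sigma_e}^+\le\av{\sigma_e}^+_\Lambda$. Subtracting and integrating, we get
\[
\sum_{e\subset\Lambda}\int_0^1\E\Big[\log\frac{\cosh w_e+\av{\sigma_e}^+\sinh w_e}{\cosh w_e+\av{\sigma_e}^0\sinh w_e}\ \Big|\ U_e>s\Big]ds=O(|\partial\Lambda|).
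\]
The terms are nonnegative and depend only on the direction of $e$, so they vanish. Thus for almost every $s$, almost surely,
\begin{equation}\label{eq:raisable}
\av{\sigma_e}^0=\av{\sigma_e}^+\quad\text{whenever }U_e>s\text{ and }J'_e>J_e .
\end{equation}
Fix such an $s\in(0,1)$.

\emph{Step 2: propagation.} For $\Lambda=\Lambda_n$ with $n\ge1$, let $\mathcal E_\Lambda$ be the property that $(\sigma_f)_{f\subset\Lambda}$ has the same law in the free and plus states. Changing the couplings inside $\Lambda$ tilts both laws by the same positive function. So $\mathcal E_\Lambda$ depends only on the other couplings.

We claim that $\mathcal E_\Lambda$ holds if $\av{\sigma_e}^0=\av{\sigma_e}^+$ for one edge $e=xy$ of $\Lambda$ and all other edges of $\Lambda$ have positive couplings. Let $f\ne e$ be an edge of $\Lambda$. Since $\Lambda$ is $2$-connected, $e$ and $f$ lie on a simple cycle in $\Lambda$. In a large box $\Lambda'$, take a monotone coupling $\omega^0\le\omega^1$ of $\phi_{\Lambda'}$ and $\phi^1_{\Lambda'}$. Perform a heat-bath update at each edge other than $f$ that touches the cycle, using the same uniform variable in both configurations. This preserves the marginals and the order.

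The conditional probability that an edge $g$ is open lies in $[p_g/(2-p_g),p_g]$. So there is an event for the uniform variables, of probability $c>0$ independent of $\Lambda'$, on which the edges of the cycle other than $e$ and $f$ become open in both configurations, and all other updated edges become closed. If moreover $\omega^0_f<\omega^1_f$, then $x$ and $y$ end up connected in $\omega^1$ but not in $\omega^0$. Hence
\[
c\operatorname{Prob}(\omega^0_f\ne\omega^1_f)\le\av{\sigma_e}^+_{\Lambda'}-\av{\sigma_e}_{\Lambda'}\longrightarrow0\quad\text{as }\Lambda'\uparrow\Z^d .
\]
The two limiting random-cluster measures therefore agree on the edges $f\ne e$ of $\Lambda$. By \eqref{eq:ES} and inclusion--exclusion, so do the laws of $(\sigma_f)_{f\ne e}$. Since $\sigma_e$ is the product of the other $\sigma_f$ along a cycle, the claim follows.

\emph{Step 3: conclusion.} Condition on $J$, and on $(J',U)$ off the edges of $\Lambda$. This determines whether $\mathcal E_\Lambda$ holds for $J^s$. Suppose $\Lambda$ has an edge $e$ with $J_e<b$. With positive conditional probability, $U_e>s$ and $J'_e>J_e$, while $U_f\le s$ and $J'_f>0$ for every other edge $f$ of $\Lambda$. By \eqref{eq:raisable} and Step 2, $\mathcal E_\Lambda$ holds almost surely on this event. Being determined by the conditioning, it holds almost surely whenever $\Lambda$ has such an edge.

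If $J\not\equiv b$, this applies to all large boxes. Every even function of the spins in $\Lambda$ is a function of $(\sigma_f)_{f\subset\Lambda}$, so the lemma follows in this case. If $J\equiv b$, then $J^s\equiv b$, and the conclusion is Theorem \ref{pure}(3).
\end{proof}

\end{document}
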